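\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\newcommand{\vr}{\varrho}
\newcommand{\vrt}{\tilde\varrho}
\newcommand{\vu}{{\bf u}}
\newcommand{\vw}{{\bf w}}
\newcommand{\vU}{{\bf U}}
\newcommand{\vV}{{\bf V}}
\newcommand{\Div}{{\rm div}\,}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\ep}{\varepsilon}
\newcommand{\tS}{\mathbb S}
\newcommand{\Ecal}{{\cal E}}

\begin{document}

\title{Spontaneous formation of vacuum in weak solutions of the compressible Navier--Stokes system: a sharp threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a viscous compressible fluid with constant viscosities and no external force can create a region of vacuum. The fluid fills a fixed or moving three-dimensional ball. Its initial density equals one, and its initial velocity is radial, has finite energy and equals $\kappa|x|^{-1}\log\log(1/|x|)$ near the centre. Let $\nu$ be the longitudinal viscosity. If $\kappa>27\nu/2$, the density of every spherically symmetric finite energy weak solution vanishes for small $t>0$ in a ball of radius $R(t)$, with $R(t)^2\sim\frac92\kappa\,t\log\log(1/t)$. If $\kappa<27\nu/2$, no such ball appears. Hence the one-dimensional theorem of Hoff and Smoller on non-formation of vacuum does not extend to three dimensions, even for arbitrarily small energy. We prove an analogous result in two dimensions.
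\end{abstract}

\noindent{\bf Keywords:} compressible Navier--Stokes equations, weak solution, vacuum, cavitation, time-dependent domain, relative energy.

\medskip
\noindent{\bf MSC:} 35Q30, 76N10

\section{Introduction}

We study the isentropic Navier--Stokes system in dimension $d\in\{2,3\}$,
\begin{gather}
\partial_t\vr+\Div(\vr\vu)=0,\label{ce}\\
\partial_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+\nabla p(\vr)=\Div\tS(\nabla\vu),\label{me}
\end{gather}
for the density $\vr$ and the velocity $\vu$. The pressure and the viscous stress are
\[
p(\vr)=\bar p\vr^\gamma,\qquad \tS(\nabla\vu)=\mu\Big(\nabla\vu+\nabla^t\vu-\frac2d\Div\vu\,\mathbb I\Big)+\eta\,\Div\vu\,\mathbb I,
\]
with constants $\bar p,\mu>0$, $\eta\ge0$ and $\gamma>1$. The pressure potential and the longitudinal viscosity are
\[
H(\vr)=\frac{p(\vr)}{\gamma-1},\qquad \nu=\frac{2(d-1)}d\mu+\eta .
\]
The fluid occupies the ball $\Omega_t=\{|x|<L(t)\}$, where $L$ is a given smooth positive function with $L(0)=1$. The choice $L\equiv1$ is allowed. We impose
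\begin{equation}\label{bc}
\vu=\vV:=\frac{L'(t)}{L(t)}x\ \text{ on }\partial\Omega_t,\qquad
\vr(0,x)=\vr_0(|x|),\quad (\vr\vu)(0,x)=(\vr_0u_0)(|x|)\frac{x}{|x|}.
\end{equation}
For spherically symmetric flows this boundary condition coincides with the Navier slip condition.

Global weak solutions of finite energy were constructed by Lions \cite{Li} and, for $\gamma>d/2$, by Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP,Fe}. Smaller exponents are treated in \cite{JZ} under spherical symmetry and in the recent preprint \cite{HPZ}. Moving domains were considered in \cite{FKNNS}. On such domains Kreml, Ne\v casov\'a and Piasecki \cite{KNP} proved local existence of strong solutions and weak-strong uniqueness. Thus weak solutions with regular data and $\inf\vr_0>0$ contain no vacuum for a short time.

It is a long-standing question whether finite energy and $\inf\vr_0>0$ are enough to prevent vacuum. In one dimension vacuum does not form, by the results of Kazhikhov and Shelukhin \cite{KS} for strong solutions and of Hoff and Smoller \cite{HS} for weak solutions. In higher dimensions Hoff \cite{Ho95} obtained solutions without vacuum for data of small energy with additional integrability of the velocity. The large spherically symmetric solutions of Hoff \cite{Ho92} and of Hoff and Jenssen \cite{HJ} may contain an empty ball around the origin, and these papers do not decide whether its radius can be positive. Xin and Yuan \cite{XY} excluded vacuum in symmetric flows under additional regularity assumptions. Novotn\'y and Pokorn\'y \cite{NP} showed that the measure of the vacuum set depends continuously on time. In the imploding solutions of \cite{MRRS} the density tends to infinity rather than to zero. We know of no earlier example of an unforced finite energy solution with constant viscosities in which a vacuum of positive measure develops from $\inf\vr_0>0$.

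Our aim is to show that this does happen, and to find the threshold in a natural family of data. The first main result is the following.

\begin{Theorem}\label{T1}
Let $d=3$ and $\vr_0\equiv1$. Let $u_0\in C^\infty(0,\infty)$ satisfy $u_0(1)=L'(0)$ and
\[
u_0(r)=\frac{\kappa}{r}\log\log\frac1r\quad\text{for small }r,\qquad\kappa>0 .
\]
There exist $t_*,r_*>0$ with the following property. For every spherically symmetric finite energy weak solution of \eqref{ce}--\eqref{bc} and every $t\in(0,t_*]$ there is $R(t)\in[0,r_*)$ such that
\begin{equation}\label{struct}
\vr(t,\cdot)=0\ \text{ in }\{|x|<R(t)\},\qquad \vr(t,\cdot)\ \text{ is continuous and positive in }\{R(t)<|x|<r_*\}.
\end{equation}
\begin{itemize}
\item[(i)] If $\kappa>\frac{27}2\nu$, then $R(t)>0$ on $(0,t_*]$ and $R(t)^2\sim\frac92\kappa\,t\log\log(1/t)$ as $t\to0$.
\item[(ii)] If $\kappa<\frac{27}2\nu$, then $R(t)=0$ on $(0,t_*]$.
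\end{itemize}
\end{Theorem}

\begin{Remark}
Such solutions exist for $\gamma>3/2$, see Section \ref{ss:weak}. The velocity is arbitrary away from the origin, so the data in (i) are dense among radial fields in $L^2$. If $L'(0)=0$, they can be supported in an arbitrarily small ball. They can then be made arbitrarily small in $W^{1,q}$ for any $q<3/2$, and hence in $H^s$ for any $s<1/2$.
\end{Remark}

In two dimensions this velocity has infinite energy, so we allow the density to be mildly unbounded at the origin. It remains bounded away from zero. Let
\begin{equation}\label{exps}
0\le a\le\frac1{10\gamma},\quad a>0\text{ if }d=2,\qquad b=1-a,\quad n=d-a,
\end{equation}
and put
\begin{equation}\label{consts}
t_1=\frac{d-1}{b(n+1)},\qquad S_1=1+t_1,\qquad c_*=\frac{b\,S_1^{2-d}}{n^2(1+b)\,t_1}.
\end{equation}

\begin{Theorem}\label{T2}
Let $d\in\{2,3\}$. Let $\vr_0,u_0\in C^\infty(0,\infty)$ satisfy $\vr_0>0$, $u_0(1)=L'(0)$ and, for some $\kappa,r_0>0$,
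\begin{equation}\label{data}
\vr_0(r)=r^{-a},\qquad u_0(r)=A(r)r^{-b},\qquad A(r):=\kappa\log\log\frac1r\qquad\text{for }r\le r_0.
\end{equation}
Then there exist $t_*,r_*>0$ such that every spherically symmetric finite energy weak solution satisfies \eqref{struct} on $(0,t_*]$. If $c_*\kappa<\nu$, then $R=0$ on $(0,t_*]$. If $c_*\kappa>\nu$, then $R>0$ on $(0,t_*]$ and
\begin{equation}\label{asym}
R(t)\sim S_1\Big(\frac{\kappa\,t\log\log(1/t)}{t_1}\Big)^{1/(1+b)}\quad\text{as }t\to0 .
\end{equation}
\end{Theorem}

For $d=3$ and $a=0$ we have $t_1=\frac12$, $S_1=\frac32$ and $c_*=\frac2{27}$. So Theorem \ref{T2} contains Theorem \ref{T1}.

Let us describe the mechanism. Let $X(t,y)$ be the distance from the origin of the particle that starts at distance $y$, and let $\varphi=yX_y/X$. An empty ball is present exactly when $\int_0\varphi\,\dd y/y<\infty$. The fast inner particles overtake the slower outer ones and form a thin expanding shell. The Reynolds number at scale $y$ is $A(y)/\nu$, and we show that once the shell has absorbed the particle $y$,
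\begin{equation}\label{law}
\varphi(t,y)=\exp\Big(-\frac{(c_*+o(1))A(y)}{\nu}\Big)=\Big(\log\frac1y\Big)^{-c_*\kappa/\nu+o(1)} .
\end{equation}
This gives the threshold.

The proof uses three known ideas. Our formula for $\varphi$ is a localized version of the representation of the density in \cite{KS}, whose radial form is used in \cite{Ho92}. The energy near the origin is controlled by the relative energy inequality of \cite{FJN,KNP}. The shell is a sticky particle flow \cite{BG}, and we identify it using the monotone structure described by Natile and Savar\'e \cite{NS}. The inviscid limit for one-dimensional pressureless gases was studied in \cite{Bo}. The main difficulty is to prove \eqref{law} for an arbitrary symmetric weak solution, on a time interval independent of $y$, with no initial information about its behaviour at the origin.

The paper is arranged as follows. Section \ref{s:prel} contains the definitions. In Section \ref{s:lag} we introduce Lagrangian coordinates away from the origin, and in Section \ref{s:en} we localize the energy. Section \ref{s:one} describes the flow at a single small scale. In Section \ref{s:proof} we prove Theorem \ref{T2}, and Section \ref{s:conc} contains final remarks. Two chain rules are justified in the Appendix.

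\section{Preliminaries}\label{s:prel}

\subsection{Weak solutions}\label{ss:weak}

\begin{Definition}
A pair $(\vr,\vu)$ is a finite energy weak solution of \eqref{ce}--\eqref{bc} on $[0,T_0]$ if the following holds.
\begin{itemize}
\item $0\le\vr\in L^\infty(L^\gamma)$, $\vr|\vu|^2\in L^\infty(L^1)$, $\vu\in L^2(H^1)$ and $\vu=\vV$ on $\partial\Omega_t$.
\item Equation \eqref{ce} and the renormalized equation
\begin{equation}\label{ren}
\partial_tB(\vr)+\Div(B(\vr)\vu)+(\vr B'(\vr)-B(\vr))\Div\vu=0
\end{equation}
hold in the weak sense, with the given initial data, on every interval $[0,t]$. Here $B\in C^1[0,\infty)$, $B(0)=0$ and $B'$ has compact support.
\item Equation \eqref{me} holds in the same sense, for smooth test functions that vanish on $\partial\Omega_t$.
\item For almost all $t$,
\begin{multline*}
\Big[\int_{\Omega_s}\tfrac12\vr|\vu|^2+H(\vr)-\vr\vu\cdot\vV\dd x\Big]_{s=0}^{s=t}+\int_0^t\!\!\int_{\Omega_s}\tS(\nabla\vu):\nabla(\vu-\vV)\\
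\le-\int_0^t\!\!\int_{\Omega_s}\big(\vr\vu\cdot\partial_t\vV+\vr\vu\otimes\vu:\nabla\vV+p(\vr)\Div\vV\big).
\end{multline*}
\end{itemize}
It is spherically symmetric if $\vr=\vr(t,r)$ and $\vu=u(t,r)x/r$, where $r=|x|$.
\end{Definition}

In particular $\vr$ and $\vr\vu$ are weakly continuous in time, with values in $L^\gamma$ and $L^{2\gamma/(\gamma+1)}$.

Weak solutions exist for $\gamma>d/2$ in a fixed ball \cite{FNP,Fe}, and for $d=3$, $\gamma>3/2$ in a moving ball (\cite{FKNNS} and \cite[Proposition 6.1]{KNP}). These constructions give symmetric solutions for symmetric data. Indeed, the regularized data, the penalization and the Galerkin spaces can be chosen invariant under $O(d)$. The Galerkin problem has a unique solution, and symmetry passes to every limit.

We need the relative energy inequality of \cite{FJN}, in the form given for moving domains in \cite[Proposition 6.2]{KNP}. Its derivation only combines the energy inequality with the weak formulation, and does not depend on $d$, $\gamma$ or $\eta$.

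\begin{Proposition}\label{P:rei}
Let $\vrt=\vrt(x)>0$ and $\vU$ be smooth, with $\vU=\vV$ on $\partial\Omega_t$. Put $\vw=\vu-\vU$ and
\[
\Ecal=\int_{\Omega_t}\tfrac12\vr|\vw|^2+E\dd x,\qquad E=H(\vr)-H'(\vrt)(\vr-\vrt)-H(\vrt).
\]
Then $\Ecal(t)+\int_0^t\int\tS(\nabla\vw):\nabla\vw\le\Ecal(0)+\int_0^t{\cal R}$, where
\[
{\cal R}=\int_{\Omega_t}-\vr\big(\partial_t\vU+\vu\cdot\nabla\vU+\nabla H'(\vrt)\big)\cdot\vw-\tS(\nabla\vU):\nabla\vw+\big(p(\vrt)-p(\vr)\big)\Div\vU+(\vrt-\vr)\vU\cdot\nabla H'(\vrt)\dd x .
\]
\end{Proposition}

By weak lower semicontinuity this holds for every $t$.

\subsection{Notation}

From now on $(\vr,u)$ is a symmetric finite energy weak solution with the data of Theorem \ref{T2}. We decrease $T_0$ so that $L\ge3/4$ on $[0,T_0]$. We decrease $r_0<1/2$ so that $A\ge1$ and $rA(r)$ is increasing on $(0,r_0]$. The constants in $\lesssim$ and $\simeq$ never depend on the solution. We write
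\[
{\rm d}V=r^{d-1}{\rm d}r,\qquad{\rm d}m=\vr\dd V,\qquad D_t=\partial_t+u\partial_r,\qquad F=\nu\,\Div\vu-p,
\]
and $m(y)=\int_0^y\vr_0\dd V$, so that $m(y)=y^n/n$ for $y\le r_0$. Radial fields are curl free. Hence the momentum equation reads
\begin{equation}\label{rme}
\frac{\rm d}{{\rm d}t}\int uf\dd m=\int uD_tf\dd m-\int F\,(r^{d-1}f)_r\dd r
\end{equation}
for compactly supported smooth fields $fx/r$. The Dirichlet norm of such a field is a multiple of
\[
\|f\|_*^2=\int\Big(f_r^2+(d-1)\frac{f^2}{r^2}\Big)\dd V .
\]
Integrating $(r^{d-2}f^2)_r$ and $(r^{d-2}uf)_r$, with $f$ compactly supported in the second case, we obtain
\begin{equation}\label{rad}
r^{d-2}f(r)^2\lesssim\|f\|_*^2,\qquad\int\Div\vu\,(r^{d-1}f)_r\dd r=\int\Big(u_rf_r+(d-1)\frac{uf}{r^2}\Big)\dd V .
\end{equation}
To a length $\lambda\le r_0$ we associate the velocity and the time
\begin{equation}\label{scales}
M_\lambda=A(\lambda)\lambda^{-b},\qquad\tau_\lambda=\lambda/M_\lambda .\qquad\text{Note that}\quad\lambda^nM_\lambda=A(\lambda)\lambda^{d-1}.
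\end{equation}

\section{Lagrangian coordinates away from the origin}\label{s:lag}

In this section we work in ${\cal O}=[0,T_0]\times(0,\frac12)$. Define
\[
I(t,r)=\int_0^rsu\dd m,\qquad K(t,r)=\int_0^ru^2\dd m,\qquad\langle p\rangle(t,r)=\frac d{r^d}\int_0^rp\dd V,
\]
where $s$ is the integration variable, and
\[
\Theta=\frac I{r^d}+d\nu\log r,\qquad q=\langle p\rangle+\frac K{r^d}-\frac{dIu}{r^{d+1}} .
\]
The function $\Theta$ is continuous in $\cal O$. On compact intervals of $r$ we have $u,q\in L^2_t(C_r)$.

Take $f=r\chi(r)$ in \eqref{rme}, with $\chi$ constant near $0$. Since $\chi'$ is an arbitrary test function and $uI_r=\vr u^2r^d$, we get
\[
D_tI=K+r^dF-d\nu r^{d-1}u+r^d\langle p\rangle .
\]
Therefore $\Theta_t$ and $u\Theta_r$ are locally integrable, and
\begin{equation}\label{theta}
D_t\Theta=F+q .
\end{equation}

\begin{Lemma}\label{L:dens}
Let ${\cal A}=[r_1/2,2r_2]\subset(0,\frac12)$, $r_1<r_2$, $T\le T_0$ and
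\[
\Lambda=\sup_{[0,T]\times\cal A}\frac{|\Theta|}\nu+\int_0^T\sup_{\cal A}\Big(\frac{|q|}\nu+\frac{u^2}{r_1^2}\Big)\dd t .
\]
Then $p(\vr)\le e^{C(\gamma)\Lambda}\max\{\nu,\sup_{\cal A}p(\vr_0)\}$ on $[0,T]\times[r_1,r_2]$.
\end{Lemma}

\begin{proof}
By \eqref{ce} and \eqref{theta}, the quantity $W=\vr^{-\gamma}e^{-\gamma\Theta/\nu}$ formally satisfies
\begin{equation}\label{W}
D_tW=\frac\gamma\nu\big(\bar pe^{-\gamma\Theta/\nu}-qW\big).
\end{equation}
Let $0\le\zeta\le1$ be smooth and supported in $\cal A$, with $\zeta=1$ on $[r_1,r_2]$ and $|\zeta'|\le4/r_1$. Set
\[
k=\sup_{\cal A}\Big(\frac{\gamma|q|}\nu+u^2\zeta'^2\Big),\qquad c_1=e^{-\gamma\Lambda}\min\Big\{\frac{\bar p}\nu,\inf_{\cal A}\vr_0^{-\gamma}\Big\},\qquad Z=c_1\zeta^2\exp\Big(-\int_0^tk\Big).
\]
Since $2\zeta\zeta'u\le1+\zeta^2\zeta'^2u^2$, we have $D_tZ\le c_1-\gamma|q|Z/\nu$. Hence $D_tZ\le D_tW$ wherever $W<Z$. Also $Z\le W$ at $t=0$.

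Let $\Psi$ be a smooth nondecreasing function that vanishes exactly on $(-\infty,0]$. We show in the Appendix that
\begin{equation}\label{chain1}
\Big[\int\Psi(Z-W)\dd m\Big]_0^t=\int_0^t\!\!\int\Psi'(Z-W)(D_tZ-D_tW)\dd m\dd s,
\end{equation}
with $D_tW$ given by \eqref{W}. Thus $W\ge Z$ almost everywhere on $\{\vr>0\}$, which is the claim.
\end{proof}

In particular $\vr$ is locally bounded in $\cal O$, and $F$ is locally square integrable.

\begin{Proposition}\label{P:flow}
Through every point of $\cal O$ there passes a unique integral curve of $u$, and the flow is locally bi-Lipschitz in $r$. Let $X(t,y)$ be the curve with $X(0,y)=y$, as long as it stays in $\cal O$. Then the mass in $\{r<X(t,y)\}$ equals $m(y)$. The functions
\[
J=\frac{X^{d-1}X_y}{y^{d-1}}=\frac{\vr_0(y)}{\vr(t,X)},\qquad\varphi=\frac{yX_y}X=\frac{y^d}{X^d}J
\]
are continuous and positive, and along every such curve
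\begin{equation}\label{phi}
\nu\log\varphi(t,y)=\Big[\frac I{X^d}\Big]_0^t+\int_0^t\Big(\frac{dIu}{X^{d+1}}-\frac K{X^d}-\langle p\rangle+p\Big)\dd s .
\end{equation}
\end{Proposition}

\begin{proof}
Integral curves exist by Carath\'eodory's theorem. By \eqref{theta}, the continuous positive function $g=r^{d-1}e^{-\Theta/\nu}$ solves
\[
g_t+(gu)_r=gf,\qquad f=(p-q)/\nu\in L^1_t(L^\infty_{loc}).
\]
We mollify this equation in $r$ and use the continuity of $g$ and $u(t,\cdot)$. For any two integral curves this gives
\begin{equation}\label{two}
\frac{\rm d}{{\rm d}t}\int_{X_1}^{X_2}g\dd r=\int_{X_1}^{X_2}gf\dd r .
\end{equation}
Gronwall's lemma yields uniqueness and the bi-Lipschitz bounds. The function $\int_0^r{\rm d}m$ is locally Lipschitz in $r$ and is annihilated by $D_t$. Hence it is constant along the flow, which gives the formula for $J$.

Differentiating \eqref{two} with respect to the label, we obtain $\nu\log J=[\Theta]_0^t+\int_0^t(p-q)$ for almost every $y$. Here $p=p(\vr_0(y)/J)$, and the other terms on the right are continuous in $(t,y)$. By Gronwall's lemma $J$ has a continuous representative. The identity then holds for every $y$, and it is equivalent to \eqref{phi}.
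\end{proof}

We write $u(t,y)$ for the velocity of the particle $y$ when no confusion can arise. We also set
\begin{equation}\label{G}
G(t,y)=\nu\log J(t,y)-\int_0^tp\dd s .
\end{equation}
This function is continuous, and $G_t=F$ along almost every curve. Let $\omega(r)$ be Lipschitz and vanish near $0$. Using \eqref{rme} with $f$ equal to $\omega$ times a cut-off function of the label, we obtain
\begin{equation}\label{mom}
\Big[\int_0^{X}\omega u\dd m\Big]_0^t=\int_0^tX^{d-1}\omega(X)\dd G+\int_0^t\!\!\int_0^X\big(\omega'u^2\dd m-F(r^{d-1}\omega)_r\dd r\big)\dd s .
\end{equation}
This holds first for almost every $y$. It then holds for every $y$ by continuity, with the Stieltjes integral understood through integration by parts. Taking $\omega=r^{1-d}$ away from the origin and subtracting the identities for two labels gives
\begin{equation}\label{BD}
G(t,y_2)-G(t,y_1)=\Big[\int_{y_1}^{y_2}\frac u{X^{d-1}}\dd m\Big]_0^t+(d-1)\int_0^t\!\!\int_{y_1}^{y_2}\frac{u^2}{X^d}\dd m\dd s .
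\end{equation}
The next lemma is proved in the Appendix. It does not require the density to be positive.

\begin{Lemma}\label{L:chain}
Let $\omega$ be Lipschitz with compact support in $(0,\frac12)$, and let $\beta'$ be Lipschitz. Then
\[
\Big[\int\omega\beta(u)\dd m\Big]_0^t=\int_0^t\!\!\int\omega'u\beta(u)\dd m\dd s-\int_0^t\!\!\int F\big(r^{d-1}\omega\beta'(u)\big)_r\dd r\dd s .
\]
\end{Lemma}

\section{Localized energy estimate}\label{s:en}

Let $\lambda$ be small, and write $r_\lambda=\max\{r,\lambda\}$. Choose a smooth density $\vrt\simeq r_\lambda^{-a}$ with $\vrt=\vr_0$ for $r\ge\lambda$ and $|\nabla\vrt|\lesssim\vrt/r_\lambda$. Let $\vU=Ux/r$, where
\[
U=\chi(r/\lambda)u_0(r)+\big(L'(t)-u_0(L(t))\big)\chi(r).
\]
Here $0\le\chi\le1$ is smooth, $\chi=0$ on $[0,\frac12]$ and $\chi=1$ on $[\frac34,\infty)$. Then $\vU=\vV$ on $\partial\Omega_t$, $U\ge0$ for $r\le r_0$, and
\begin{equation}\label{U}
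|\vU|+r_\lambda|\nabla\vU|\lesssim A(\lambda)r_\lambda^{-b},\qquad|\partial_t\vU|\lesssim1 .
\end{equation}

\begin{Proposition}\label{P:en}
Let $w=u-U$. For every $T\ge1$ and all small $\lambda$,
\[
\sup_{t\le T\tau_\lambda}\Big(\Ecal(t)+M_\lambda^2\int\frac{\lambda^4\dd m}{(\lambda^2+r^2)^2}\Big)+\int_0^{T\tau_\lambda}\big(\|w\|_*^2+A(\lambda)\|U\|_*^2\big)\dd t\le C_T\lambda^nM_\lambda^2 .
\]
\end{Proposition}

\begin{proof}
We drop the index $\lambda$ from $M$ and $\tau$, and write $A=A(\lambda)$. Put
\[
e=\lambda^nM^2=A^2\lambda^{d-1-b},\qquad h=\frac M\tau\,\frac{\lambda^2}{\lambda^2+r^2},\qquad{\cal Y}=\tau^2\int h^2\dd m .
\]
By \eqref{exps} we have $1+b<d<2+2b$. Hence $\Ecal(0)+{\cal Y}(0)\lesssim e$ and $\|U\|_*^2\lesssim\lambda^d/\tau^2=e/(A\tau)$.

Next, $|\nabla h|\lesssim h/\lambda\le\tau^{-2}$ and $|U|\lesssim M$. So the continuity equation gives ${\cal Y}'\lesssim({\cal Y}+\Ecal)/\tau$.

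We now estimate $\cal R$. From \eqref{U},
\[
|\nabla\vU|\lesssim1/\tau,\qquad|\partial_t\vU|+|\vU\cdot\nabla\vU|+|\nabla H'(\vrt)|\lesssim h .
\]
Therefore the first term of $\cal R$ is bounded by $C(\Ecal+{\cal Y})/\tau$. The dissipation is a positive multiple of $\|w\|_*^2$, so the second term is bounded by half of the dissipation plus $Ce/\tau$. Finally, $p(\vr)+\vr\vrt^{\gamma-1}\lesssim E+\vrt^\gamma$. Hence the last two terms are bounded by
\[
C\int(E+\vrt^\gamma)Ar_\lambda^{-1-b}\dd x\lesssim\frac\Ecal\tau+A\lambda^{-1/10}\lesssim\frac{\Ecal+e}\tau ,
\]
because $e/\tau=A^3\lambda^{d-2-2b}\ge A\lambda^{-4/5}$. Proposition \ref{P:rei} and Gronwall's lemma finish the proof.
\end{proof}

\section{The flow at a single scale}\label{s:one}

\subsection{The limit flow}

Consider sticky particles with mass function $m(y)=y^n/n$ and initial velocity $y^{-b}$. The initial momentum of the labels below $y$ is $Q_0(y)=y^{d-1}/(d-1)$. With the constants \eqref{consts}, put
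\[
Y(t)=(t/t_1)^{1/(1+b)},\qquad S(t)=S_1Y(t),\qquad
\tilde X(t,y)=\begin{cases}S(t),&y\le Y(t),\\ y+ty^{-b},&y\ge Y(t).\end{cases}
\]
The function $\tilde X$ is continuous, and $\tilde X_y\ge1-bt_1>0$ for $y>Y$. A direct computation gives
\begin{equation}\label{shell}
m(Y)S'=Q_0(Y),
\end{equation}
so the shell carries the momentum of the particles it has absorbed.

Let $\tilde u=\tilde X_t$ and $\tilde\Delta(t,y)=Q_0(y)-\int_0^y\tilde u\dd m$. Since $Q_0/m$ is decreasing, \eqref{shell} implies
\begin{equation}\label{tD}
\tilde\Delta\ge0,\qquad\tilde\Delta=0\ \text{ for }y\ge Y(t).
\end{equation}
The particle $y=1$ joins the shell at time $t_1$, and the constant $c_*$ arises as
\begin{equation}\label{cstar}
m(1)\int_{t_1}^\infty\frac{S''}{S^{d-1}}\dd t=-\frac b{n(1+b)^2}\int_{t_1}^\infty\frac{S^{2-d}}{t^2}\dd t=-c_* .
\end{equation}
The goal of this section is the following result.

\begin{Proposition}\label{P:one}
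\begin{itemize}
\item[(a)] Let $T\ge1$. For small $\lambda$ the curve $X(\cdot,\lambda)$ exists on $[0,T\tau_\lambda]$. On this interval $|G(t,\lambda)|\le C_TA(\lambda)$, and $X(t,\lambda)/\lambda-\tilde X(t/\tau_\lambda,1)\to0$ uniformly as $\lambda\to0$.
\item[(b)] For every $\vartheta>0$ there is $N>t_1$ such that, for every $N'>N$ and all sufficiently small $\lambda$,
\[
|\nu\log\varphi(t,\lambda)+c_*A(\lambda)|\le\vartheta A(\lambda)\qquad\text{for }N\tau_\lambda\le t\le N'\tau_\lambda .
\]
\end{itemize}
\end{Proposition}

\subsection{Rescaling and smallness of the pressure}

Until the end of Section \ref{s:one} we measure length, time, velocity and density in the units $\lambda$, $\tau_\lambda$, $M_\lambda$ and $\lambda^{-a}$. The equations keep their form, with $\nu$ and $\bar p$ replaced by
\[
\ep=\nu/A(\lambda),\qquad p_*=\bar p\lambda^{a-a\gamma}M_\lambda^{-2}\lesssim\lambda .
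\]
The functions $J$ and $\varphi$ are unchanged, and $G$ is divided by $A(\lambda)$. Since $\log(1/\lambda)=e^{\nu/(\kappa\ep)}$,
\begin{equation}\label{tiny}
\lambda^c\exp(\ep^{-C})\to0\qquad\text{for all }c,C>0 .
\end{equation}
For $r\le r_0/\lambda$ the data are $\vr_0=r^{-a}$ and $u_0=r^{-b}A(\lambda r)/A(\lambda)$. The last quotient tends to $1$ and is at most $1+\log_+(1/r)$.

We fix $T$, work on $[0,T]$ and let $\lambda\to0$. The solution is allowed to vary with $\lambda$, and constants may depend on $T$. By \eqref{U} and Proposition \ref{P:en} we have $u=U+w$, where
\begin{equation}\label{bounds}
\begin{gathered}
|U|\lesssim(1+r)^{-b},\qquad\int_0^T\big(\|U\|_*^2+\ep\|w\|_*^2\big)\dd t\lesssim1,\\
\int\big(w^2+(1+r)^{-4}\big)\dd m\lesssim1,\qquad\int_0^rp\dd V\lesssim1+r^d .
\end{gathered}
\end{equation}

Put $\delta=\ep^{12}$ and apply Lemma \ref{L:dens}, in the new units, with $r_1=\delta$ and $r_2=\delta^{-2}\ll r_0/\lambda$. By \eqref{bounds} and \eqref{rad} we have $\Lambda\le\ep^{-C}$. So $p\le\exp(\ep^{-C})$ on $[\delta,\delta^{-2}]$, with a larger $C$. Since $p^2=p_*^{1/\gamma}p^{2-1/\gamma}\vr$, the mass bound in \eqref{bounds} and \eqref{tiny} give
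\begin{equation}\label{psmall}
\sup_t\int_\delta^{\delta^{-2}}p^2\dd V=O(\ep^j)\qquad\text{for every }j .
\end{equation}

\subsection{One-sided estimates}

We first show that almost no fluid moves towards the origin.

\begin{Lemma}\label{L:in}
The function $v=\max\{-u,0\}$ satisfies
\[
\sup_t\int_{\ep^2}^{1/\delta}v^2\dd m+\int_0^T\sup_{\ep^2\le r\le1/\delta}v^2\dd t\lesssim\ep^6 .
\]
\end{Lemma}

\begin{proof}
Let $\chi=\big(\min\{r^{1/2},1,(\delta r)^{-1/2}\}-\delta^{1/2}\big)_+$. This function is supported in $[\delta,\delta^{-2}]$, and $\chi'^2\le(\chi^2+\delta)/(2r^2)$. On its support $u_0\ge0$ and $U\ge0$. Thus $v=0$ initially and $v\le|w|$.

We apply Lemma \ref{L:chain} with $\omega=\chi^2$ and $\beta(u)=v^2/2$. By \eqref{rad},
\[
\frac12\frac{\rm d}{{\rm d}t}\int\chi^2v^2\dd m+\ep\|\chi v\|_*^2=\ep\int\chi'^2v^2\dd V-\int\chi\chi'v^3\dd m-\int p\,(r^{d-1}\chi^2v)_r\dd r .
\]
The first term on the right is at most $\frac\ep2\|\chi v\|_*^2+\ep\delta\|w\|_*^2$. In the second term $\chi'<0$ only for $r>1/\delta$. There $|\chi\chi'|\le\delta$ and $v\lesssim\|w\|_*$, so this term is at most $C\delta\|w\|_*$. By \eqref{psmall} the third term is at most $\frac\ep4\|\chi v\|_*^2+\delta$. Therefore
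\[
\sup_t\int\chi^2v^2\dd m+\ep\int_0^T\|\chi v\|_*^2\dd t\lesssim\delta\ep^{-1/2}.
\]
On $[\ep^2,1/\delta]$ we have $\chi^2\gtrsim\ep^2$ and, by \eqref{rad}, $v^2\lesssim\ep^{-4}\|\chi v\|_*^2$. The claim follows.
\end{proof}

Consequently, while a curve stays in $[\ep^2,1/\delta]$, its total inward displacement is $O(\ep^3)$. Fix $y_2\ge1$. By \eqref{bounds}, some particle with label in $[y_2,2y_2]$ satisfies $\int|u|\dd t\le C(y_2)$ up to its exit from $\{r<1/\delta\}$. So it does not exit, and neither do the particles below it. Hence for $2\ep^2\le y\le y_2$ the curves exist on $[0,T]$, and
\begin{equation}\label{X}
y/2\le X(t,y)\le C(y_2),\qquad\int_0^T(X_t)_-\dd t\lesssim\ep^3,\qquad\int_0^T|X_t|\dd t\le C(y_2).
\end{equation}
In particular, the mass in $\{r<2\ep^2\}$ is $O(\ep^{2n})$.

Let $\omega_0$ be a cut-off function with $\omega_0=0$ for $r\le\ep^2$, $\omega_0=1$ for $r\ge2\ep^2$ and $0\le\omega_0'\lesssim\ep^{-2}$. For every fixed $r_3$,
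\begin{equation}\label{err}
\sup_t\int_0^{2\ep^2}|u|\dd m+\int_0^T\!\!\int\omega_0'u^2\dd m\dd t+\int_0^T\!\!\int_{\ep^2}^{r_3}\Big(\ep|u_r|+\ep\frac{|u|}r+p\Big)r^{d-2}\dd r\dd t=o(1).
\end{equation}
Indeed, the first term is $O(\ep^n)$. By \eqref{rad} the second is at most $C\ep^{-2+2n+2(2-d)}\int\|u\|_*^2\dd t\lesssim\ep^{1-2a}$. The third is $O((\ep|\log\ep|)^{1/2})$ by the Cauchy--Schwarz inequality and \eqref{psmall}.

Define
\[
Q(t,y)=\int_0^{X(t,y)}u\dd m,\qquad\Delta=Q_0-Q .
\]
By \eqref{bounds}, for bounded labels
\begin{equation}\label{hold}
|Q(t,y)|\lesssim m(y)^{1/2},\qquad|Q(t,y)-Q(t,y')|\lesssim|m(y)-m(y')|^{1/2}.
\end{equation}

\begin{Lemma}\label{L:Q}
Uniformly for $t\in[0,T]$ and for $y$ in compact subsets of $(0,\infty)$,
\begin{gather}
-o(1)\le\Delta\le Q_0+o(1),\label{D1}\\
G(t,y)=-X^{1-d}\Delta(t,y)+\int_0^t\Delta\,\partial_s(X^{1-d})\dd s+o(1),\label{D2}\\
\ep\log J=G+o(1),\qquad\Delta\le C\ep\log_+(1/J)+o(1).\label{D3}
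\end{gather}
\end{Lemma}

\begin{proof}
Lemma \ref{L:in} and \eqref{err} give $Q\ge-o(1)$, which is the upper bound in \eqref{D1}.

For the lower bound fix $y$ and $\sigma>0$, and put $c=y^{-b}$. Let $\beta$ be smooth and convex, with $\beta''$ compactly supported and
\[
(u-c-\sigma)_+\le\beta(u)\le(u-c)_+ .
\]
Let $\omega=\omega_0$ for $r\le1/\delta$, and let $\omega$ decrease linearly in $\log r$ to $0$ on $[\delta^{-1},\delta^{-2}]$. We use Lemma \ref{L:chain} and \eqref{rad}. The viscous terms containing $\beta''u_r^2$ and $u\beta'/r^2$ have the good sign, and the pressure term is $o(1)$ by \eqref{psmall}. Thus
\[
\Big[\int\omega\beta(u)\dd m\Big]_0^t\le\int_0^t\!\!\int\omega'u\beta(u)\dd m\dd s+\ep\int_0^t\!\!\int|\omega'|\beta'(u)|u_r|\dd V\dd s+o(1).
\]
The region $r\le2\ep^2$ contributes $o(1)$ by \eqref{err}. For $r\ge1/\delta$ the first integrand is nonpositive. There $U\le c/2$, so $\beta'(u)\le2|w|/c$, and the second integral is at most $C\ep|\log\delta|^{-1}\int\|w\|_*\|u\|_*\dd t=o(1)$. By dominated convergence for the initial term,
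\[
Q(t,y)\le(c+\sigma)m(y)+\int(r^{-b}-c)_+r^{-a}\dd V+o(1)=Q_0(y)+\sigma m(y)+o(1).
\]
This proves \eqref{D1} for fixed $y$. Uniformity in $y$ follows from \eqref{hold}.

Next, \eqref{mom} with $\omega=\omega_0$ and \eqref{err} give $\int_0^tX^{d-1}\dd G=-\Delta+o(1)$. We integrate $X^{1-d}$ against this function of $t$ and integrate by parts. In view of \eqref{X} the result is \eqref{D2}.

In particular $G$ is bounded. By \eqref{G} we have $\ep\log J\ge G\ge-C$, so $p\le p_*e^{C/\ep}=o(1)$ along these curves. This gives the first part of \eqref{D3}. By \eqref{D1} and \eqref{X}, the integral in \eqref{D2} is at most $o(1)$. Hence $X^{1-d}\Delta\le-G+o(1)$, and the second part follows.
\end{proof}

\subsection{Convergence to the limit flow}

\begin{Lemma}\label{L:conv}
We have $X\to\tilde X$ locally uniformly in $[0,T]\times(0,\infty)$, and $X_t\to\tilde u$ in $L^2_{loc}([0,T)\times(0,\infty))$.
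\end{Lemma}

\begin{proof}
Since $J\log_+(1/J)\le1$, \eqref{D1} and \eqref{D3} imply
\begin{equation}\label{compl}
\int_{y_1}^{y_2}|\Delta|X_y\dd y=o(1)\qquad\text{for fixed }0<y_1<y_2 .
\end{equation}
Let $\chi\ge0$ be smooth, nonincreasing and compactly supported, with $\chi=1$ on $[0,r_3]$. By \eqref{X} we can take $r_3$ so large that $\chi'(X)\ne0$ implies $y>Y(T)$, and hence $\tilde\Delta=0$. Put $\xi=X-\tilde X$. We have $\xi_t\dd m=(\tilde\Delta-\Delta)_y\dd y$. An integration by parts, with \eqref{hold} for the boundary term, gives
\[
\frac12\frac{\rm d}{{\rm d}t}\int_{y_1}^\infty\chi(X)\xi^2\dd m\le\frac12\int_{y_1}^\infty\chi'u\xi^2\dd m+\int_{y_1}^\infty(\Delta-\tilde\Delta)\big(\chi\,(X_y-\tilde X_y)+\chi'\xi X_y\big)\dd y+Cm(y_1)^{1/2}.
\]
The first term on the right is at most $o(1)$, by Lemma \ref{L:in} and $\chi'\le0$. The second is at most $o(1)$ as well. Indeed, the terms containing $\Delta X_y$ are small by \eqref{compl}, we have $-\Delta\tilde X_y\le o(1)$ by \eqref{D1}, and \eqref{tD} gives $\tilde\Delta X_y\ge0$ and $\tilde\Delta\tilde X_y=0$.

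Letting $\lambda\to0$ and then $y_1\to0$, we find that $X\to\tilde X$ in $L^\infty_t(L^2_{loc})$. The convergence is locally uniform, because $X$ is monotone in $y$ and $\tilde X$ is continuous. It follows that $X_t\to\tilde u$ weakly in $L^2_{loc}$.

Now take instead a smooth, nonincreasing, compactly supported $\chi$ with $\chi'<0$ on $[0,r_3]$. By \eqref{rme} with $f=\chi\omega_0$ and by \eqref{err},
\[
\int_0^T\!\!\int(T-t)|\chi'|\omega_0u^2\dd m\dd t=T\int\chi u_0\vr_0\dd V-\int_0^T\!\!\int\chi u\dd m\dd t+o(1).
\]
By \eqref{shell} the limit flow satisfies the same identity exactly, with $\omega_0=1$. The right-hand side is linear in the velocity, and small labels contribute little to it by \eqref{bounds}. So it converges to the corresponding expression for the limit flow, and therefore the left-hand side does too. Weak convergence and convergence of these weighted norms imply strong convergence.
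\end{proof}

\begin{proof}[Proof of Proposition \ref{P:one}]
Part (a) follows from Lemmas \ref{L:Q} and \ref{L:conv} at $y=1$.

For (b) take $T=N'+1$. It suffices to prove the estimate along a subsequence of an arbitrary sequence $\lambda\to0$. By Lemma \ref{L:conv} we may therefore fix $s\in[N,N']$ such that $X_t(s,\cdot)\to\tilde u(s,\cdot)$ in $L^2_{loc}$.

By the same lemma, the mean value of $J(s,\cdot)$ over $[Y(T),2Y(T)]$ is comparable to $1$. By continuity this interval contains a label $y_2$ with $J(s,y_2)\simeq1$. Then $G(s,y_2)=o(1)$ by \eqref{D3}. We pass to the limit in \eqref{BD} with $y_1=1$ and obtain
\[
G(s,1)\to-\int_1^{Y(s)}\Big(\int_0^s\tilde X^{1-d}\,{\rm d}_t\tilde u\Big)\dd m .
\]
The velocity $\tilde u$ changes only in the shell, where $\tilde X=S$. By \eqref{shell}, the momentum gained by the labels $y>1$ equals the momentum lost by the labels $y<1$. The momentum of the latter is constant up to time $t_1$ and equals $m(1)S'$ afterwards. Hence, by \eqref{cstar},
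\[
G(s,1)\to m(1)\int_{t_1}^sS^{1-d}S''\dd t=-c_*+O(1/N).
\]
By \eqref{D1}, \eqref{D2} and \eqref{X}, the oscillation of $G(\cdot,1)$ on $[N,N']$ is at most $3Q_0(1)S(N)^{1-d}+o(1)$. Both errors are small for large $N$, independently of $N'$. Finally, $\ep\log\varphi=G+o(1)$ by \eqref{D3} and \eqref{X}. Returning to the original units gives (b).
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{s:proof}

We now use the original units. The next proposition shows that $\varphi(t,y)$ changes very little after the time $N\tau_y$. It is the precise form of \eqref{law}.

\begin{Proposition}\label{P:all}
Let $0<\vartheta<c_*/8$, and let $N$ be given by Proposition \ref{P:one}. There is $y_0>0$ such that all curves with labels $y\le y_0$ exist up to the time $t_0=N\tau_{y_0}$, and
\[
|\nu\log\varphi(t,y)+c_*A(y)|\le3\vartheta A(y)\qquad\text{for }N\tau_y\le t\le t_0 .
\]
\end{Proposition}

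In the proof we choose $N'\gg N$ first and $y_0$ afterwards. The implicit constants may depend on $N$, but not on $N'$ or $y_0$. We use a continuity argument based on the weaker bound
\begin{equation}\label{weak}
\varphi(t,z)\le\exp\Big(-\frac{c_*A(z)}{2\nu}\Big).
\end{equation}
We take $y_0$ so small that the right-hand side is at most $\frac1{10}$ for $z\le y_0$.

\subsection{Estimates on a dyadic time interval}

\begin{Lemma}\label{L:dy}
Let $\lambda\le y_0$, $s=N\tau_\lambda$ and $\sigma=y/\lambda\le\frac12$. Suppose that, for $t$ in an interval ${\cal I}\subset[s,2s]$, the curves with labels $z\in[y,\lambda]$ exist and satisfy \eqref{weak}. Then on $\cal I$
\begin{equation}\label{dy1}
\lambda\sigma^{1/10}\lesssim X(t,y)\lesssim\lambda,\qquad|u(t,y)|\lesssim\sigma^{-1/10}\bar u(t),
\end{equation}
where $\bar u$ does not depend on $y$ and $\int_s^{2s}\bar u^2\dd t\lesssim\tau_\lambda M_\lambda^2$. Moreover, along the curve $X(\cdot,y)$,
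\begin{equation}\label{dy2}
\sup_{\cal I}\frac{|I|}{X^d}+\int_{\cal I}\frac{|Iu|}{X^{d+1}}\dd t\lesssim A(\lambda)\sigma^{1/2}.
\end{equation}
\end{Lemma}

\begin{proof}
Write $M=M_\lambda$ and $A=A(\lambda)$. Propositions \ref{P:one}(a) and \ref{P:en} give, on $[s,2s]$,
\begin{equation}\label{dy0}
X(t,\lambda)\simeq\lambda,\qquad K(t,X(t,\lambda))\lesssim\lambda^nM^2,\qquad\int_s^{2s}\|u\|_*^2\dd t\lesssim\lambda^nM^2 .
\end{equation}
The first estimate in \eqref{dy1} follows from
\begin{equation}\label{Xphi}
X(t,y)=X(t,\lambda)\exp\Big(-\int_y^\lambda\varphi(t,z)\frac{{\rm d}z}z\Big).
\end{equation}

For almost every $t$, some label in $[\lambda/2,\lambda]$ has speed at most $CM$. Hence, by \eqref{weak} and \eqref{Xphi},
\[
|u(t,y)|\lesssim M+\|u\|_*\Big(\int_{X(t,y)}^{X(t,\lambda)}r^{1-d}\dd r\Big)^{1/2}\lesssim M+\|u\|_*\Big(X(t,y)^{2-d}e^{-c_*A/(2\nu)}\log\frac1\sigma\Big)^{1/2}.
\]
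So we can take $\bar u=M+\lambda^{1-d/2}e^{-c_*A/(4\nu)}\|u\|_*$. The bound on its $L^2$ norm follows from \eqref{dy0}, since $\lambda^{2-d}\lambda^n=A\tau_\lambda$ and $Ae^{-c_*A/(2\nu)}\lesssim1$.

Finally, $|I|\le X\sqrt{m(y)K}\lesssim XA\lambda^{d-1}\sigma^{n/2}$ by \eqref{scales}. Thus the left-hand side of \eqref{dy2} is at most $CA\sigma^{n/2-2/5}$, and $n\ge19/10$.
\end{proof}

For a given $y$ we apply the lemma on the intervals $[s_j,2s_j]$, where $s_j=2^jN'\tau_y=N\tau_{\lambda_j}\le t_0$ and $j\ge0$. Since $rA(r)$ is increasing, $\tau_{\lambda_j}/\tau_y\le(\lambda_j/y)^3$. Therefore
\begin{equation}\label{sum}
\sum_jA(\lambda_j)\Big(\frac y{\lambda_j}\Big)^{1/2}\lesssim A(y)\Big(\frac N{N'}\Big)^{1/6}.
\end{equation}

\subsection{Proof of Proposition \ref{P:all}}

For $t\le N'\tau_y$ the assertions follow from Proposition \ref{P:one}.

\medskip
\noindent{\it Upper bound.} Fix $y_1>0$. Suppose that up to a time $T_1\le t_0$ all curves with labels $z\in[y_1,y_0]$ exist, and that they satisfy \eqref{weak} whenever $N\tau_z\le t$. Let $y\in[y_1,y_0]$ and $N'\tau_y\le t'\le t\le T_1$. We drop the two nonpositive terms in \eqref{phi} and use \eqref{dy2} and \eqref{sum}. If $N'$ is large, this gives
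\begin{equation}\label{up}
\nu\log\varphi(t,y)\le\nu\log\varphi(t',y)+\vartheta A(y)+\int_{t'}^tp\dd s .
\end{equation}

Put $\varphi_*=e^{-c_*A(y)/\nu}=(\log\frac1y)^{-c_*\kappa/\nu}$. At a time $s\in[s_j,2s_j]$ at which $\varphi(s,y)\ge\varphi_*$, estimate \eqref{dy1} gives
\[
\vr=\frac{y^{d-a}}{X^d\varphi}\lesssim\lambda_j^{-a}\Big(\frac y{\lambda_j}\Big)^{9d/10-a}\Big(\log\frac1y\Big)^{c_*\kappa/\nu}\lesssim\lambda_j^{-a}\Big(\log\frac1{\lambda_j}\Big)^{c_*\kappa/\nu}.
\]
Hence $p\lesssim\lambda_j^{-1/2}\lesssim s^{-1/2}$ at such times.

Let $t'$ be the last time in $[N'\tau_y,t]$ at which $\varphi\le\varphi_*$, or $t'=N'\tau_y$ if there is no such time. In both cases $\nu\log\varphi(t',y)\le(\vartheta-c_*)A(y)$, and the integral in \eqref{up} is at most $Ct_0^{1/2}\le\vartheta$. Thus
\[
\nu\log\varphi(t,y)\le(3\vartheta-c_*)A(y),
\]
which is strictly stronger than \eqref{weak}. By \eqref{dy1} the curves stay in a compact subset of $\cal O$. By continuity we may therefore take $T_1=t_0$. Since $y_1$ was arbitrary, all the curves exist up to time $t_0$ and the upper bound holds.

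\medskip
\noindent{\it Lower bound.} It remains to estimate the terms $K/X^d$ and $\langle p\rangle$ in \eqref{phi}. Lemma \ref{L:dy} now applies to every label $y\le\lambda/2$, at all times in $[s,2s]\cap[0,t_0]$. The labels in $(0,y]$ carry all the mass in $\{r<X(t,y)\}$. So \eqref{dy1} gives $K\lesssim\lambda^n\sigma^{n-1/5}\bar u^2$, and hence
\begin{equation}\label{Kb}
\int_{[s,2s]\cap[0,t_0]}\frac K{X^d}\dd t\lesssim A(\lambda)\sigma^{n-1/2}.
\end{equation}

To treat the pressure, let $N'\tau_y\le t\le t_0$, and define $s$ and $\lambda$ by $t=2s=2N\tau_\lambda$. By \eqref{Xphi} we have $X(\cdot,z)\gtrsim\lambda(z/\lambda)^{1/10}$ on $[s,2s]$ for all $z\le\lambda$. Together with \eqref{dy1} and \eqref{dy0} this yields
\[
\sup_{[s,2s]}\int_0^\lambda\frac{|u|}{X^{d-1}}\dd m+\int_s^{2s}\!\!\int_0^\lambda\frac{u^2}{X^d}\dd m\dd t'\lesssim A(\lambda),
\]
where the inner integrals are taken over labels. By \eqref{BD} and Proposition \ref{P:one}(a), the oscillation of $G(\cdot,z)$ on $[s,2s]$ is therefore at most $CA(\lambda)$, uniformly in $z\le\lambda$. Now \eqref{G} implies
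\[
\partial_t\big(J^\gamma e^{-\gamma G/\nu}\big)=\frac{\gamma\bar p}\nu\,\vr_0^\gamma\,e^{-\gamma G/\nu}.
\]
Integrating over $[s,2s]$, we get $p\lesssim e^{CA(\lambda)}/t$ at time $t$ for all labels $z\le\lambda$. Since $p=\bar p^{1/\gamma}p^{1-1/\gamma}\vr$,
\[
\langle p\rangle(t,X(t,y))\lesssim\Big(\frac{e^{CA(\lambda)}}t\Big)^{1-1/\gamma}\frac{m(y)}{X(t,y)^d}\lesssim\Big(\log\frac1\lambda\Big)^Ct^{-1+1/\gamma}\lambda^{-a}\lesssim t^{-1+1/(2\gamma)}.
\]
In the last step we used $\lambda\gtrsim t$ and \eqref{exps}. The time integral of this bound is at most $\vartheta$ if $y_0$ is small.

We now use \eqref{phi} between the times $N'\tau_y$ and $t$, and drop the term $p\ge0$. With \eqref{dy2}, \eqref{Kb} and \eqref{sum} we obtain $\nu\log\varphi(t,y)\ge-(c_*+3\vartheta)A(y)$. \hfill$\square$

\subsection{The vacuum region}

Let $0<t\le t_0$, and put
\[
R(t)=\lim_{y\to0}X(t,y).
\]
By Proposition \ref{P:flow}, the ball $\{r<R(t)\}$ has mass at most $m(y)$ for every $y>0$. So $\vr(t,\cdot)=0$ almost everywhere in it. By the same proposition, $\vr(t,\cdot)$ is continuous and positive on $(R(t),X(t,y_0)]$, and $X(t,y_0)\ge y_0/2=:r_*$.

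Define $\lambda$ by $t=N\tau_\lambda$. Then
\[
R(t)=X(t,\lambda)\exp\Big(-\int_0^\lambda\varphi(t,y)\frac{{\rm d}y}y\Big)\lesssim\lambda .
\]
So \eqref{struct} holds if $t_*$ is small. For $y\le\lambda$, Proposition \ref{P:all} states that
\[
\Big(\log\frac1y\Big)^{-(c_*+3\vartheta)\kappa/\nu}\le\varphi(t,y)\le\Big(\log\frac1y\Big)^{-(c_*-3\vartheta)\kappa/\nu}.
\]

If $c_*\kappa<\nu$, we choose $\vartheta$ with $(c_*+3\vartheta)\kappa<\nu$. Then the integral diverges, and $R(t)=0$.

If $c_*\kappa>\nu$, we choose $\vartheta$ with $(c_*-3\vartheta)\kappa>\nu$. Then the integral is finite, so $R(t)>0$. Moreover the integral tends to zero as $t\to0$, and Proposition \ref{P:one}(a) gives
\[
R(t)\sim\lambda S(N)=S_1\big(tA(\lambda)/t_1\big)^{1/(1+b)} .
\]
Since $A(\lambda)\sim\kappa\log\log(1/t)$, this is \eqref{asym}. Theorem \ref{T2} is proved. \hfill$\square$

\section{Concluding remarks}\label{s:conc}

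The boundary entered the proof only through Proposition \ref{P:en}. The threshold depends neither on the motion of the wall nor on $\bar p$ or $\gamma$. If the initial density in Theorem \ref{T1} is a constant $\bar\vr$, we divide the equations by $\bar\vr$ and find that vacuum forms when $\bar\vr\kappa>18\mu+\frac{27}2\eta$.

No selection criterion that respects spherical symmetry can remove the vacuum, because the theorems apply to every symmetric finite energy weak solution. We do not assert that such a solution is unique.

Three questions are not settled here. The first is the borderline case $c_*\kappa=\nu$, which requires the next term in \eqref{law}. The second is whether the same data admit non-symmetric weak solutions without vacuum. The third is whether vacuum can develop from smooth initial data. Our initial velocity is singular at one point, and by weak-strong uniqueness \cite{FJN,KNP} some lack of regularity is necessary for vacuum to appear instantaneously.

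\appendix
\section{Appendix}

\noindent{\bf Proof of \eqref{chain1}.} We write
\[
\vr\Psi(Z-W)=\vr\Psi(Z)+\Phi(\vr,\Theta,Z),\qquad\Phi=\vr\big(\Psi(Z-\vr^{-\gamma}e^{-\gamma\Theta/\nu})-\Psi(Z)\big).
\]
Both terms vanish where $Z=0$, and $\Theta$ and $Z$ range over bounded sets. For the first term we use $\Psi(Z)$ as a test function in \eqref{ce}.

The function $\Phi$ is smooth and vanishes at $\vr=0$. Since $\gamma>1$, the functions $\Phi$, $\vr\Phi_\vr$, $\Phi_\Theta$ and $\Phi_Z$ tend to zero as $\vr\to\infty$. Hence $\Phi$ can be approximated, uniformly together with these three derivatives, by finite sums of products $B(\vr)f(\Theta,Z)$ with $B$ admissible in \eqref{ren} and $f$ smooth.

The function $\tilde f=f(\Theta,Z)$, multiplied by a cut-off in $r$, is continuous and satisfies $\tilde f_t\in L^1$ and $\tilde f_r\in L^\infty_t(L^1_r)$. Also $u\in L^2_t(L^\infty_r)$ on its support. By mollification $\tilde f$ is therefore an admissible test function in \eqref{ren}. This gives the chain rule for each product. In the resulting identity the approximated quantities are multiplied only by the integrable functions $\Div\vu$, $D_t\Theta$, $D_tZ$ and $u$. So we can pass to the limit, and \eqref{theta} gives \eqref{chain1}. \hfill$\square$

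\medskip
\noindent{\bf Proof of Lemma \ref{L:chain}.} By a partition of unity it suffices to prove the identity for a weight $\omega(t,r)$ supported in a short tube of integral curves, with $u\omega'$ replaced by $D_t\omega$. We label the curves of the tube by their position $\xi$ at a fixed time. By Proposition \ref{P:flow} this change of variables is bi-Lipschitz in space, also where $\vr=0$.

The function $\hat\vr=\vr X^{d-1}X_\xi\ge0$ is bounded and independent of $t$, and $\hat u=u(t,X)$ belongs to $L^2_t(H^1_\xi)$. Since $\vr$ is locally bounded, we may use in \eqref{rme} Lipschitz test functions transported by the flow. This gives
\[
\frac{\rm d}{{\rm d}t}\int\hat\vr\hat u\psi\dd\xi=-\int F\,(X^{d-1}\psi)_\xi\dd\xi ,
\]
so that $\partial_t(\hat\vr\hat u)\in L^2_t(H^{-1}_\xi)$.

Let $\hat u_k$ be one-sided mollifications of $\hat u$ in time. They converge in $L^2(H^1)$. Because $\hat\vr$ does not depend on $t$, the derivatives $\partial_t(\hat\vr\hat u_k)$ converge in $L^2(H^{-1})$. Testing the difference of two such equations with $\psi^2(\hat u_k-\hat u_l)$ shows that $\hat\vr^{1/2}\hat u_k$ converges in $C_t(L^2_{loc})$, up to the initial time. The weak continuity of $\vr u$ identifies the limit at every time.

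The chain rule holds for $\hat u_k$. We have $\beta'(\hat u_k)\to\beta'(\hat u)$ weakly in $L^2(H^1)$, $\hat\vr\beta(\hat u_k)\to\hat\vr\beta(\hat u)$ in $C_t(L^1_{loc})$, and $D_t\omega\in L^2_t(L^\infty)$. So we can pass to the limit $k\to\infty$. \hfill$\square$

\end{document}
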